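\documentclass[12pt]{article}
\usepackage{amsfonts,amsthm,amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{example}{Example}[section]
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\D}{\mathcal D}
\newcommand{\Per}{\mathrm{Per}}

\title{On the intersection of subgroups in locally indicable groups:
the Hanna Neumann inequality and the inertia of periodic subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A subgroup of a locally indicable group $G$ is called null if its first $L^2$-homology dies in $G$.
Let $\beta(H)$ be the first $L^2$-Betti number of a subgroup $H$ relative to its intersections with the maximal null subgroups.
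In a free group this is the reduced rank.
We prove that $\beta$ satisfies the strengthened Hanna Neumann inequality in every locally indicable group, provided that one of the two subgroups is tame.
Free groups, special groups and torsion-free one-relator groups are tame.
We also show that the periodic subgroup of any family of injective endomorphisms of $G$ is inert with respect to tame subgroups.
This extends theorems of Bestvina--Handel and Dicks--Ventura to this setting.
The proofs use no geometry of $G$ and no supply of finite covers.
\end{abstract}

\section{Introduction}
\label{sec1}
Howson~\cite{H54} showed that finitely generated subgroups $U,W$ of a free group have a finitely generated intersection.
The sharp bound is the strengthened Hanna Neumann inequality of Friedman~\cite{F15} and Mineyev~\cite{M12},
\begin{equation}
\sum_{UgW} b(U\cap gWg^{-1})\le b(U)\,b(W),
\label{eq1}
\end{equation}
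where $b(H)=\max\{\mathrm{rk}(H)-1,0\}$ and the sum runs over the double cosets.
For some subgroups $W$ the factor $b(W)$ can be dropped, and such subgroups are in particular \emph{inert}.
Dicks and Ventura~\cite{DV96} proved that fixed subgroups of injective endomorphisms are inert, which sharpens the solution of Scott's conjecture by Bestvina and Handel~\cite{BH92}.
Inertia was later proved for echelon subgroups by Rosenmann~\cite{R13}, for retracts by Antol\'in and Jaikin-Zapirain~\cite{AJ22}, and for all compressed subgroups by Jaikin-Zapirain~\cite{J24}.

The number $b(H)$ is the first $L^2$-Betti number of $H$, and from now on we use $b$ in this sense for all groups.
It is then natural to ask in which groups these theorems remain true.
Inequality~\eqref{eq1} was proved for surface groups in~\cite{AJ22}, and for hyperbolic limit groups by Brown and Kharlampovich~\cite{BK23}.
Fisher and Morales~\cite{FM23} proved it for all limit groups and for toral relatively hyperbolic graphs of free groups with cyclic edge groups.
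These proofs go through the $L^2$-Hall property, which is established by constructing finite covers.
Antol\'in, Martino and Schwabrow~\cite{AMS14} proved a relative version, for the Kurosh rank in free products of right-orderable groups.
Some relative form is unavoidable in general.
Indeed, \eqref{eq1} fails as soon as a subgroup $U$ with $b(U)=0$, such as $F_2\times\ZZ$, contains a subgroup $W\cong F_2$.

In this paper $G$ is an arbitrary countable \emph{locally indicable} group: every non-trivial finitely generated subgroup maps onto $\ZZ$.
We call a subgroup \emph{null} if its first $L^2$-homology maps to zero in that of $G$.
The maximal null subgroups form a canonical malnormal family.
We let $\beta(H)$ be the first $L^2$-Betti number of $H$ relative to its intersections with them.
Always $\beta(H)\le b(H)$ and $\beta(G)=b(G)$, and $\beta=b$ if no null subgroup contains $F_2$.
We prove that
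$$
\sum_{UgW}\beta(U\cap gWg^{-1})\le\beta(U)\,\beta(W)
$$
for every subgroup $W$ and every virtually tame subgroup $U$ (Theorem~\ref{thHN}).
We also prove that the factor $\beta(W)$ can be dropped when $W$ is the periodic subgroup of a family of injective endomorphisms of $G$ (Theorem~\ref{thPer}).

Here a group is \emph{tame} if $b(Q)\le\dim H_1(Q;\QQ)$ for all its finitely generated subgroups $Q$.
The results thus apply to a free subgroup $U$ of any locally indicable group.
They apply to all pairs of subgroups in any torsion-free one-relator group and in any locally indicable virtually special group.
We know of no locally indicable group that is not tame, but we have not been able to remove the hypothesis.

In Section~\ref{sec2} we set up an induction on rational expressions.
It is a variant of the complexity of Dicks, Herbera and S\'anchez~\cite{DHS04}, which was also used in~\cite{JL20}.
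Section~\ref{sec3} contains the main step, Theorem~\ref{thT}, which determines the first $L^2$-homology classes of a tame subgroup that die in $G$.
For the trivial subgroup it amounts to the $L^2$-subgroup rigidity that Jaikin-Zapirain~\cite{J24} introduced and proved for free groups.
In Section~\ref{sec4} we prove a Hanna Neumann inequality for vector spaces and combine the two results.
The use of generic twists there was suggested by~\cite{J17} and~\cite{AJ22}, and the linear algebra is that of Artin's lemma in Galois theory.
Section~\ref{sec5} treats periodic subgroups, and Section~\ref{sec6} lists open problems.

\section{Linnell rings and monomials}
\label{sec2}
All groups are countable and locally indicable.
For a group $H$, let $\mathcal N(H)$ be its von Neumann algebra, $\mathcal U(H)$ the algebra of affiliated operators, and $\D(H)$ the division closure of $\CC H$ in $\mathcal U(H)$.
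Injective homomorphisms induce embeddings of all three rings.
By Jaikin-Zapirain and L\'opez-\'Alvarez~\cite{JL20}, $\D(H)$ is a division ring.
We use the following standard facts (see~\cite[Chapter 10]{L02} and~\cite{JL20}).
\begin{itemize}
\item[(D1)] $b(H)=\dim_{\D(H)}H_1(H;\D(H))$, and $\D(H)$ is the union of the rings $\D(P)$ with $P\le H$ finitely generated.
\item[(D2)] For $L\le H$ the sum $\D(L)H=\sum_{Lh}\D(L)h$ is direct, so it equals $\D(L)\otimes_{\CC L}\CC H$.
If $L$ has finite index then $\D(L)H=\D(H)$.
\item[(D3)] Let $\nu:H\to\ZZ$ be a homomorphism with kernel $N$.
The ring $\D(N)H$ is graded by $\nu$, and is a skew Laurent polynomial ring over $\D(N)$ if $\nu\ne0$.
Its left and right ring of fractions is $\D(H)$.
\end{itemize}
By (D3) each $d\in\D(H)$ has a Laurent expansion $d=\sum_{k\ge k_0}d_k$ into homogeneous \emph{components}.
The expansion is compatible with passing to subgroups.
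We write $d^{<m}=\sum_{k<m}d_k$.

\begin{defn}[Sums and monomials]
Sums and monomials over $G$ are formal expressions, defined together by recursion.
A \emph{sum} is an expression $u=y_1g_1+\dots+y_rg_r$, where the $y_i$ are monomials and $g_i\in G$.
It is \emph{normalized} if $r\ge1$ and $g_1=1$.
A \emph{monomial} is an expression $y=c\,u_1^{-1}\cdots u_n^{-1}$, where $c\in\CC^\times$, $n\ge0$, and the $u_i$ are normalized sums whose values in $\D(G)$ are non-zero.
The \emph{labels} of an expression are the elements of $G$ that occur in it at any depth.
The \emph{weights} are the ordinals
$$
w(u)=\omega^{w(y_1)}\oplus\dots\oplus\omega^{w(y_r)},\qquad
w(y)=\omega^{w(u_1)}\oplus\dots\oplus\omega^{w(u_n)},
$$
where $\oplus$ is the natural sum.
\end{defn}
All weights are less than $\varepsilon_0$, so $w<\omega^w$.
We denote an expression and its value by the same letter.
Conjugating all labels by $g$ conjugates the value and preserves the weight.
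Hence a product of terms of the form $yg$ is again of this form.
Also, the inverse of a non-zero sum $\sum y_ig_i$ is $u^{-1}g_1^{-1}$, where $u$ is a normalized sum of the same weight.
It follows that every element of $\D(G)$ is the value of a sum.

\begin{lemma}
Let $x$ be a monomial or a normalized sum, and let $H$ be the group generated by its labels.
Let $\nu:H\to\ZZ$ be a non-zero homomorphism with kernel $N$.
Then each component $x_k$ is the value of a sum $\sum y'_jg'_j$, where $g'_j\in H$, $\nu(g'_j)=k$ and the labels of $y'_j$ lie in $N$, such that:
\begin{itemize}
\item[(i)] if $x$ is a normalized sum, then this sum has weight less than $w(x)$;
\item[(ii)] if $x$ is a monomial, then $w(y'_j)<w(x)$ for all $j$.
\end{itemize}
\label{lemExp}
\end{lemma}
\begin{proof}
We follow the recursive construction of $x$.
An expression with all labels in $N$ is homogeneous of degree $0$.

Let $x=\sum y_ig_i$ be a normalized sum.
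If the labels of $y_i$ lie in $N$, then $y_ig_i$ contributes to $x_k$ either itself or nothing.
Otherwise, by (ii), it contributes a sum of weight less than $\omega^{w(y_i)}$.
This proves (i) if the second case occurs.
If it does not, then $\nu(g_i)\ne0=\nu(g_1)$ for some $i$, so at least one term contributes nothing, and again (i) holds.

Let $x$ be a monomial, and let $u^{-1}$ be one of its factors having a label outside $N$.
By (i), each component $u_k$ is a sum of weight less than $w(u)$.
Let $u_l$ be the lowest non-zero component.
Then $u_l^{-1}=v^{-1}g$, where $v$ is a normalized sum with labels in $N$ and $w(v)<w(u)$.
The expansion
$$
u^{-1}=\sum_{n\ge0}\bigl(-u_l^{-1}(u-u_l)\bigr)^nu_l^{-1}
$$
shows that each component of $u^{-1}$ is a finite sum of finite products of $u_l^{-1}$ and the $u_k$.
So it is a sum of terms $y'g'$ in which every inverted factor of $y'$ has weight less than $w(u)$.
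Thus $w(y')<\omega^{w(u)}$.
The factors of $x$ with labels in $N$ contribute only conjugates of themselves, and (ii) follows by multiplying out.
\end{proof}

As a first application we recognize the rings $\D(L)$ inside $\D(G)$.
For a countable $G$-set $X$, let $\Lambda_X$ be the free abelian group on symbols $t_x$, $x\in X$, with $gt_xg^{-1}=t_{gx}$.
The group $\Lambda_X\rtimes G$ is locally indicable.

\begin{lemma}
If $0\ne d\in\D(G)$ satisfies $t_xd=dt_y$ in $\D(\Lambda_X\rtimes G)$, then $d\in\D(G_x)g$ for some $g\in G$ with $gy=x$.
\label{lemInt}
\end{lemma}
\begin{proof}
We use induction on the weight of a sum representing $d$, for all $G$ at once.
After multiplying $d$ on the right by a group element and changing $y$ accordingly, we may assume that the sum is normalized.
We may also assume that its labels generate $G$.
If $G=1$ then $d$ is a scalar and $x=y$.

Otherwise choose an epimorphism $\nu:G\to\ZZ$ with kernel $N$, and $\tau$ with $\nu(\tau)=1$.
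Extend $\nu$ by zero on $\Lambda_X$.
Comparing components gives $t_xd_k=d_kt_y$.
By Lemma~\ref{lemExp}, $d_k\tau^{-k}$ is a sum over $N$ of smaller weight.
By induction each non-zero $d_k$ lies in $\D(N_x)g_k$ for some $g_k$ with $g_ky=x$.
Let $g$ be one of the $g_k$ and put $e=dg^{-1}$.
All components of $e$ lie in the graded ring $S'=\D(N_x)G_x$.

The non-zero homogeneous elements of $S'$ are invertible, so $S=\D(N)G$ has a homogeneous basis as a left $S'$-module.
Write $eq=p$ with $p,q\in S$ and $q\ne0$.
Choose a coordinate function $\pi:S\to S'$ with $\pi(q)\ne0$.
Applying $\pi$ to each component of $eq=p$ gives $e\,\pi(q)=\pi(p)$.
Hence $e\in\D(G_x)$.
\end{proof}

For an endomorphism $\theta$ of $G$, let $\Per(\theta)$ be the subgroup of elements fixed by some positive power of $\theta$.
For a set $\Theta$ of endomorphisms put $\Per(\Theta)=\bigcap_{\theta\in\Theta}\Per(\theta)$.

\begin{lemma}
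Let $\Theta$ be a set of injective endomorphisms of $G$.
Every $d\in\D(G)$ that is fixed by $\Theta$ lies in $\D(\Per(\Theta))$.
\label{lemFix}
\end{lemma}
\begin{proof}
Put $W=\Per(\Theta)$.
The elements $a=(1+d^*d)^{-1}$ and $da$ lie in $\mathcal N(G)$ and are fixed by each $\theta\in\Theta$.
Their Fourier coefficients are square summable and constant along forward $\theta$-orbits.
Since $\theta$ is injective, these coefficients vanish outside $\Per(\theta)$.
So $a,da\in\mathcal N(W)$ and $d\in\mathcal U(W)$.
Take $X=G/W$ and $x=W$.
The element $t_x$ centralizes $W$, so it commutes with $d$, and Lemma~\ref{lemInt} applies.
\end{proof}

\section{Separated sets}
\label{sec3}
For a non-empty $H$-set $Z$, let $\Delta_Z\subset\CC Z$ be the span of the differences $z-z'$.
We put
$$
V_H(Z)=\D(H)\otimes_{\CC H}\Delta_Z,\qquad [z,z']=1\otimes(z-z').
$$

\begin{defn}[Saturated and separated sets]
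The $H$-set $Z$ is \emph{saturated} if every element of $H$ fixes a point of $Z$.
It is \emph{separated} if $[z,z']\ne0$ in $V_H(Z)$ whenever $z\ne z'$.
A \emph{separating sequence} on $Z$ is a sequence ${\sim_1}\supseteq{\sim_2}\supseteq\cdots$ of invariant equivalence relations such that each quotient $Z_m=Z/{\sim_m}$ is separated and $\bigcap_m{\sim_m}$ is equality.
\end{defn}
These notions pass to subgroups of $H$, and quotients of saturated sets are saturated.
We record four simple facts.
\begin{itemize}
\item[(S1)] In a separated set, an element $h\ne1$ has at most one fixed point.
Indeed, if it fixes $z$ and $z'$ then $(h-1)[z,z']=0$.
\item[(S2)] If $\sim$ is an invariant equivalence relation, then the kernel of $V_H(Z)\to V_H(Z/{\sim})$ is spanned by the $[z,z']$ with $z\sim z'$.
Hence, for any subspace $E$ of $V_H(Z)$, the invariant relation $[z,z']\in E$ has a separated quotient.
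\item[(S3)] If $Y\subset Z$ is non-empty and invariant and $H$ acts freely on $Z-Y$, then $\Delta_Z/\Delta_Y$ is a free module.
So $V_H(Y)\to V_H(Z)$ is injective, and its codimension is the number of orbits in $Z-Y$.
\item[(S4)] If all stabilizers $H_z$ are non-trivial, then $V_H(Z)$ is naturally the quotient of $H_1(H;\D(H))$ by the span of the images of the $H_1(H_z;\D(H))$.
This follows from the sequence $0\to\Delta_Z\to\CC Z\to\CC\to0$, since $H_0(H_z;\D(H))=0$.
If the stabilizers are infinite cyclic then $V_H(Z)=H_1(H;\D(H))$.
\end{itemize}

\begin{defn}[Tame group]
A locally indicable group is \emph{tame} if $b(Q)\le\dim H_1(Q;\QQ)$ for every finitely generated subgroup $Q$.
\end{defn}

\begin{lemma}
The following groups are tame.
\begin{itemize}
\item[(i)] Groups that are residually (amenable and locally indicable).
These include free groups, limit groups and subgroups of right-angled Artin groups.
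\item[(ii)] Locally indicable groups of cohomological dimension at most $2$ whose second $L^2$-Betti number vanishes.
These include torsion-free one-relator groups~\cite{Ho82,DL07}.
\end{itemize}
\label{lemTame}
\end{lemma}
\begin{proof}
Let $Q\ne1$ be a finitely generated subgroup.
In case (i), $\D(Q)$ is the universal division ring of fractions of $\CC Q$~\cite[Corollary 1.3]{J21}.
So $\dim\D(Q)\otimes_{\CC Q}M\le\dim\CC\otimes_{\CC Q}M$ for finitely presented modules $M$, and hence for finitely generated ones.
For the augmentation ideal this reads $b(Q)+1\le\dim H_1(Q;\QQ)$.

In case (ii), Jaikin-Zapirain and Linton~\cite{JL25} show that $Q$ is of type $\mathrm{FP}_2(\QQ)$ and has vanishing second $L^2$-Betti number.
So $-b(Q)=\chi(Q)\ge1-\dim H_1(Q;\QQ)$.
\end{proof}

\begin{theorem}
Let $Z$ be a saturated and separated $G$-set, and let $L\le G$ be virtually tame.
Then $V_L(Z)\to V_G(Z)$ is injective.
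\label{thT}
\end{theorem}

The proof occupies the rest of this section.
We truncate the Laurent expansions in a proof that an element vanishes.
This gives simpler proofs that the truncated element vanishes modulo the terms of a separating sequence, and then we must pass to the limit.
We begin with the easy case of this passage.

\begin{lemma}
Suppose that $b(P)<\infty$, and let $Z$ be a saturated $P$-set with a separating sequence.
If $\xi\in V_P(Z)$ vanishes in every $V_P(Z_m)$, then $\xi=0$.
\label{lemFin}
\end{lemma}
\begin{proof}
Let $Y\subset Z$ consist of all points with non-trivial stabilizer together with finitely many free orbits, chosen so that $\xi$ comes from $V_P(Y)$.
By (S3) and (S4), $V_P(Y)$ has finite dimension.
So the descending kernels of the maps $V_P(Y)\to V_P(Y/{\sim_m})$ are constant from some $m_0$ on.
If $y,y'\in Y$ and $y\sim_{m_0}y'$, then $[y,y']$ vanishes in every $V_P(Z_m)$.
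As the $Z_m$ are separated, $y\sim_my'$ for all $m$, and so $y=y'$.

Thus $Y$ embeds in $Z_{m_0}$.
Every non-trivial element of $P$ fixes a point of $Y$, so by (S1) the action on the complement of $Y$ is free.
By (S3), $V_P(Y)\to V_P(Z_{m_0})$ is injective, and the lemma follows.
\end{proof}

\begin{defn}[Certificate]
Let $L\le G$, let $Z$ be a $G$-set and let $\xi\in V_L(Z)$.
A \emph{certificate} for $\xi$ over $G$ consists of finitely many monomials $y_i$, elements $\delta_i\in\Delta_Z$, elements $r_{ie}\in\CC G$ and differences $\epsilon_e=z_e-z'_e$, such that
\begin{itemize}
\item[(C1)] $\delta_i=0$ unless all labels of $y_i$ lie in $L$, and $\xi=\sum_iy_i\otimes\delta_i$;
\item[(C2)] $\delta_i=\sum_er_{ie}\epsilon_e$ for every $i$;
\item[(C3)] $\sum_iy_ir_{ie}=0$ for every $e$.
\end{itemize}
Its \emph{weight} is $\bigoplus_i\omega^{w(y_i)}$, and its \emph{labels} are those of the $y_i$.
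\end{defn}
If $\xi$ vanishes in $V_G(Z)$ then it has a certificate.
To see this, write $\xi$ as in (C1), present the right $\CC G$-module $\D(G)$ as a quotient of the free module on all monomials, and use right exactness of the tensor product.

If all labels lie in a subgroup $H$, we may assume that $r_{ie}\in\CC H$.
Indeed, write $r_{ie}=\sum_gr_{ieg}\,g$, where $g$ runs over representatives of the cosets $Hg$ and $r_{ieg}\in\CC H$.
By (D2), $\sum_iy_ir_{ieg}=0$ for each $e$ and $g$, so we may replace the $\epsilon_e$ by the $g\epsilon_e$.
In particular, if all labels lie in $L$ then $\xi=0$ by (C2) and (C3).

\begin{lemma}
Let $L\le H$, let $Z$ be a separated $H$-set, and fix a certificate over $H$ for $\xi\in V_L(Z)$.
Let $\nu:H\to\ZZ$ be an epimorphism that is non-zero on some label.
Put $N=\ker\nu$, $L_0=L\cap N$ and
$$
\xi^{<m}=\sum_iy_i^{<m}\otimes\delta_i\ \in\ \D(L_0)L\otimes_{\CC L}\Delta_Z=V_{L_0}(Z).
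$$
Then the $N$-set $Z$ has a separating sequence such that, for every $m\ge1$:
\begin{itemize}
\item[(a)] if $h\in H$, $\nu(h)\ge0$ and $z\sim_mz'$, then $hz\sim_mhz'$;
\item[(b)] if $h\in H$ and $\nu(h)\ge m$, then each $h\delta_i$ vanishes in $\Delta_{Z_m}$;
\item[(c)] the image of $\xi^{<m}$ in $V_{L_0}(Z_m)$ has a certificate over $N$ of smaller weight.
\end{itemize}
\label{lemTrunc}
\end{lemma}
\begin{proof}
Let $C$ bound $|\nu|$ on the supports of the $r_{ie}$.
In $V_N(Z)=\D(N)H\otimes_{\CC H}\Delta_Z$, let $E_m$ be the $\D(N)$-span of the elements $h\otimes\epsilon_e$ with $\nu(h)\ge m-C$.
Define $z\sim_mz'$ by $[z,z']\in E_m$.
These relations descend, and their quotients are separated by (S2).
Statement (a) is clear, and (b) follows from (C2).

Suppose that $z\sim_mz'$ for all $m$.
Let $\lambda:V_H(Z)\to\D(H)$ be a linear functional.
On the image of $E_m$, the values of $\lambda$ have no components below degree $m-C'$, where $C'$ does not depend on $m$.
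So $\lambda([z,z'])=0$.
As $\lambda$ is arbitrary and $Z$ is separated, $z=z'$.
Thus we have a separating sequence.

For (c), we write each $y_i^{<m}$ as a finite sum of terms $y'g$, where $y'$ has its labels in $N$.
If $y_i$ has all its labels in $N$, there is the single term $y_i$.
Otherwise we use Lemma~\ref{lemExp}, and all $y'$ have smaller weight than $y_i$.
If $\delta_i\ne0$, then $g\in L$ and the labels of $y'$ lie in $L_0$.
The monomials $y'$ will form the new certificate.
Its weight is smaller, since some $y_i$ has a label outside $N$.

Choose $\tau$ with $\nu(\tau)=1$.
The new relations are indexed by the pairs $(e,l)$ with $l<m-C$.
To a term $y'g$ of $y_i^{<m}$ we attach the image of $g\delta_i$ in $\Delta_{Z_m}$ and the coefficients $(gr_{ie})_l\,\tau^{-l}\in\CC N$.
These vanish for all but finitely many $l$.
To $(e,l)$ we attach the image of $\tau^l\epsilon_e$.
Then (C1) holds.
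Condition (C2) holds because
$$
g\delta_i=\sum_{e,l}(gr_{ie})_l\,\tau^{-l}\cdot\tau^l\epsilon_e,
$$
and the terms with $l\ge m-C$ vanish in $\Delta_{Z_m}$.
Finally, for $l<m-C$ the component of degree $l$ of $\sum_iy_ir_{ie}$ involves only the $y_i^{<m}$.
Its vanishing is the new condition (C3).
\end{proof}

We call $P\le G$ \emph{relatively indicable} if, for every finite set $T\subset G$ not contained in $P$, some epimorphism $\langle P,T\rangle\to\ZZ$ vanishes on $P$.

\begin{lemma}
Let $P\le G$ be relatively indicable with $b(P)<\infty$, and let $Z$ be a saturated and separated $G$-set.
Then $V_P(Z)\to V_G(Z)$ is injective.
\label{lemRel}
\end{lemma}
\begin{proof}
Keeping $P$ fixed and letting $G$ and $Z$ vary, we show by induction on the weight that an element $\xi\in V_P(Z)$ with a certificate is zero.
Let $H$ be generated by $P$ and the labels.
We may take the certificate over $H$.
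If $H=P$ then $\xi=0$.

Otherwise choose an epimorphism $\nu:H\to\ZZ$ that vanishes on $P$.
It is non-zero on some label, so Lemma~\ref{lemTrunc} applies, and $\xi^{<m}=\xi$ for all $m\ge1$.
The subgroup $P$ is relatively indicable in $\ker\nu$.
By (c) and induction, $\xi$ vanishes in every $V_P(Z_m)$.
Now apply Lemma~\ref{lemFin}.
\end{proof}

The next lemma is the only place where tameness is used.

\begin{lemma}
Let $A$ be a tame group, and let $Z$ be a saturated $A$-set with a separating sequence.
If $\xi\in V_A(Z)$ vanishes in every $V_A(Z_m)$, then $\xi=0$.
\label{lemChain}
\end{lemma}
\begin{proof}
By (D1), $\xi$ comes from $V_{P_0}(Z)$ for some subgroup $P_0$ with a finite number $n$ of generators.
Let $\mathcal Q$ be the family of finitely generated subgroups $Q\ge P_0$ of $A$ that have no non-zero homomorphism to $\QQ$ vanishing on $P_0$.
This family is closed under finite joins, so its union $P$ is a subgroup.
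For $Q\in\mathcal Q$ tameness gives $b(Q)\le\dim H_1(Q;\QQ)\le n$.
Homology commutes with direct limits, so $b(P)\le n$.

We claim that $P$ is relatively indicable in $A$.
Let $T\subset A$ be a finite set not contained in $P$.
For $Q\in\mathcal Q$ we have $\langle Q,T\rangle\notin\mathcal Q$.
So some non-zero homomorphism $\langle Q,T\rangle\to\QQ$ vanishes on $P_0$, and therefore on $Q$.
The homomorphisms vanishing on $Q$ thus form a non-zero subspace of $\QQ^T$, which decreases as $Q$ grows.
A non-zero vector common to all these subspaces defines a homomorphism on $\langle P,T\rangle$ that vanishes on $P$ and has infinite cyclic image.
This proves the claim.

Choose a preimage of $\xi$ in $V_P(Z)$.
It vanishes in every $V_P(Z_m)$ by Lemma~\ref{lemRel}, so it is zero by Lemma~\ref{lemFin}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thT}]
If $L_1$ has finite index in $L$ then $V_{L_1}(Z)=V_L(Z)$ by (D2).
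So we may assume that $L$ is tame.
Letting $G$, $Z$ and the tame subgroup $L$ vary, we show by induction on the weight that an element $\xi\in V_L(Z)$ with a certificate is zero.

Let $H$ be generated by the labels.
We may replace $G$ by $H$ and $L$ by $L\cap H$.
If $H=1$ then $\xi=0$.
Otherwise choose an epimorphism $\nu:H\to\ZZ$ and apply Lemma~\ref{lemTrunc}.
Let $K_m$ be the kernel of $V_{L_0}(Z)\to V_{L_0}(Z_m)$.
By (c) and induction, $\xi^{<m}\in K_m$ for every $m$.

Put $S=\D(L_0)L$.
By (D3) there is $0\ne q\in S$ such that $qy_i\in S$ whenever $\delta_i\ne0$.
We may assume that $q$ has no components of negative degree.
Consider the element
$$
\eta=\sum_iqy_i\otimes\delta_i\ \in\ S\otimes_{\CC L}\Delta_Z=V_{L_0}(Z),
$$
where the sum is over the $i$ with $\delta_i\ne0$.
For every $m$ we have
$$
\eta=q\,\xi^{<m}+\sum_iq(y_i-y_i^{<m})\otimes\delta_i.
$$
The first term lies in $K_m$ by (a) and (S2).
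Each $q(y_i-y_i^{<m})$ belongs to $S$ and has only components of degree at least $m$.
So the second term lies in $K_m$ by (b).
Lemma~\ref{lemChain}, applied to $L_0$, gives $\eta=0$.
The image of $\eta$ in $V_L(Z)$ is $q\xi$, and hence $\xi=0$.
\end{proof}

\section{Null subgroups and intersections}
\label{sec4}
Fix $G\ne1$ and put $V=H_1(G;\D(G))$.
For $H\le G$, let $A_H$ be the image of $H_1(H;\D(H))$ in $V$.
It is a $\D(H)$-subspace, it increases with $H$, and $A_{gHg^{-1}}=gA_H$.

\begin{defn}[Null subgroups and the relative Betti number]
A subgroup $H\le G$ is \emph{null} if $A_H=0$.
For any $H\le G$, we let $\beta(H)$ be the dimension of the quotient of $H_1(H;\D(H))$ by the span of the images of the $H_1(H\cap R;\D(H))$, where $R$ runs over the maximal null subgroups.
\end{defn}
Every subgroup $H$ with $b(H)=0$ is null.
The partition in the next theorem is a variant of one found by Peterson and Thom~\cite{PT11}.

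\begin{theorem}
Every non-trivial element of $G$ lies in exactly one maximal null subgroup, and these subgroups are malnormal.
For every $H\le G$ we have $\dim_{\D(H)}A_H\le\beta(H)$, with equality if $H$ is virtually tame.
\label{thNull}
\end{theorem}
\begin{proof}
The $G$-set $Z'=\bigsqcup_{g\ne1}G/\langle g\rangle$ is saturated, and $V_G(Z')=V$ by (S4).
Let $Z$ be its quotient by the relation $[z,z']=0$.
By (S2), $Z$ is saturated and separated, and $V_G(Z)=V$.
All its points have non-trivial stabilizers.

For $H\ne1$, let $Z_H$ be the set of points of $Z$ with non-trivial stabilizer in $H$.
By (S4), $A_H$ is the image of $V_H(Z_H)$ in $V$.
So $H$ is null if and only if $Z_H$ is a single point.
By (S1) this happens if and only if $H$ fixes a point of $Z$.
Hence the maximal null subgroups are the point stabilizers, and the first assertion follows from (S1).

By (S4) again, $\beta(H)=\dim V_H(Z_H)\ge\dim A_H$.
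If $H$ is virtually tame, both maps in $V_H(Z_H)\to V_H(Z)\to V$ are injective, by (S3) and Theorem~\ref{thT}.
\end{proof}

The counting is done by a statement about vector spaces, which needs no tameness.
We call a $\D(W)$-subspace $B$ of a $\D(G)$-vector space \emph{independent} if a $\D(W)$-basis of $B$ is linearly independent over $\D(G)$.
Throughout, $0\cdot\infty=0$.

\begin{theorem}
Let $U,W\le G$ and put $L_g=U\cap gWg^{-1}$.
Let $A$ be a $\D(U)$-subspace and $B$ a $\D(W)$-subspace of a left $\D(G)$-vector space $E$.
Then
$$
\sum_{UgW}\dim_{\D(L_g)}(A\cap gB)\le\dim_{\D(U)}A\cdot\dim_{\D(W)}B.
$$
If $B$ is independent, then the sum is at most $\dim_{\D(U)}A$.
\label{thLin}
\end{theorem}
\begin{proof}
Let $X=G/U\sqcup G/W$, $\Gamma=\Lambda_X\rtimes G$, $\D=\D(\Gamma)$ and $E'=\D\otimes_{\D(G)}E$.
Let $s$ and $t$ be the generators of $\Lambda_X$ at the points $U$ and $W$, and put $t_g=gtg^{-1}$.
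Choose representatives $g$ of the double cosets, and for each of them a $\D(L_g)$-basis of $A\cap gB$.
To a basis vector $v$ belonging to $g$ we attach the array
$$
\mathbf a(v,g)=(s^it_g^jv)_{i,j\in\ZZ}
$$
with entries in $E'$.
We show that these arrays are linearly independent over $\D$, and then we bound the dimension of their span.

Suppose that $\sum_{k=1}^nd_k\,\mathbf a(v_k,g_k)=0$ is a shortest dependence, with $d_1=1$.
The dependences among these $n$ arrays then form a line.
Using a $\D(G)$-basis of $E$, write the arrays as the rows of a matrix over $\D$, which has rank $n-1$.
Let $\psi$ be the injective endomorphism of $\Gamma$ that fixes $G$ and squares the elements of $\Lambda_X$.
It carries this matrix to the submatrix given by even $i$ and $j$, so the submatrix also has rank $n-1$.
Both $(d_k)$ and $(\psi(d_k))$ lie in its left kernel, and hence $\psi(d_k)=d_k$.
Since $\Per(\psi)=G$, Lemma~\ref{lemFix} gives $d_k\in\D(G)$.

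Replacing $i$ by $i+1$ shows that $(d_ks)$ is also a dependence.
So $d_ks=sd_k$, and $d_k\in\D(U)$ by Lemma~\ref{lemInt}.
Replacing $j$ by $j+1$ gives in the same way $d_kt_{g_k}=t_{g_1}d_k$.
We apply Lemma~\ref{lemInt} to the group $U$.
It shows that $d_k\in\D(L_{g_1})u$ for some $u\in U$ with $ug_kW=g_1W$.
Thus $g_k=g_1$ and $d_k\in\D(L_{g_1})$ for all $k$.
The entry $i=j=0$ now contradicts the choice of the basis of $A\cap g_1B$.
So the arrays are independent.

Let $\mathcal A$ be the $\D$-span of the sequences $(s^ia)_{i\in\ZZ}$ with $a\in A$.
Let $\mathcal B$ be the $\D$-span of the sequences $(t^jv)_{j\in\ZZ}$ with $v\in B$.
Since $s$ commutes with $\D(U)$ and $t$ commutes with $\D(W)$, we have $\dim\mathcal A\le\dim A$ and $\dim\mathcal B\le\dim B$.
The identities
$$
s^it_g^jv=t_g^j\cdot s^iv=s^ig\cdot t^j(g^{-1}v)
$$
show that every column ($j$ fixed) of an array in the span lies in $\mathcal A$, and every row ($i$ fixed) lies in $\mathcal B$.

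If $B$ is independent, a sequence in $\mathcal B$ is determined by its entry at $j=0$.
An array in the span is then determined by one column, and the second assertion follows.

For the first assertion we may assume that $p=\dim B$ is finite.
The shift acts on $\mathcal B$ as a $\D$-linear automorphism.
Let $\mathcal B_m$ consist of the sequences in $\mathcal B$ that vanish for $0\le j<m$.
If $\mathcal B_m=\mathcal B_{m+1}$, then this finite-dimensional space is mapped into, and so onto, itself by the shift.
Its elements vanish at $j=0$, so it is zero.
Hence $\mathcal B_p=0$.
An array in the span is therefore determined by $p$ of its columns, and the span has dimension at most $p\dim A$.
\end{proof}

\begin{theorem}
Let $G$ be a locally indicable group and let $U,W\le G$, with $U$ virtually tame.
Then
$$
\sum_{UgW}\beta(U\cap gWg^{-1})\le\beta(U)\,\beta(W).
$$
If $A_W$ is independent, then the sum is at most $\beta(U)$.
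\label{thHN}
\end{theorem}
\begin{proof}
Each $L_g=U\cap gWg^{-1}$ is virtually tame, so $\beta(L_g)=\dim A_{L_g}$ by Theorem~\ref{thNull}.
Also $A_{L_g}\subset A_U\cap gA_W$.
Apply Theorem~\ref{thLin} to $A_U$ and $A_W$, whose dimensions are at most $\beta(U)$ and $\beta(W)$.
\end{proof}

\begin{corollary}
Suppose in addition that $U$ contains no free subgroup of rank $2$ that is null in $G$.
Then $\beta=b$ on the subgroups of $U$, and \eqref{eq1} holds for every $W\le G$.
In particular, if such a $U$ is free of finite rank, then it has finitely generated intersection with every finitely generated subgroup of $G$.
\label{corAbs}
\end{corollary}
\begin{proof}
A locally indicable group $H$ with $b(H)>0$ contains $F_2$, by Peterson and Thom~\cite{PT11} and the Atiyah conjecture~\cite{JL20}.
So $b(L\cap R)=0$ for every $L\le U$ and every null $R$, and hence $\beta(L)=b(L)$.
The rest follows from Theorem~\ref{thHN}, since $\beta(W)\le b(W)\le\mathrm{rk}(W)$.
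\end{proof}

\begin{remark}
The constant is optimal: if $b(G)=1$, equality holds in Theorem~\ref{thHN} for subgroups of finite index.
An echelon subgroup $W$ of a free group has a Fox Jacobian in echelon form with non-zero pivots.
So $A_W$ is independent, and the second assertion of the theorem contains the main result of~\cite{R13}.
\end{remark}

In free-by-cyclic groups the null subgroups have a familiar description.
It agrees with the peripheral structure found by Linton~\cite{Li25}.

\begin{proposition}
Suppose that $G$ is finitely generated and has a subgroup $G_0=F\rtimes\ZZ$ of finite index, where $F$ is free of any rank.
Then every maximal null subgroup $R$ is virtually $F_n\rtimes\ZZ$ with $0\le n<\infty$.
\label{prFbc}
\end{proposition}
\begin{proof}
Put $R_0=R\cap G_0$ and $E=R\cap F$.
The claim is clear if $E$ is cyclic or trivial.
Otherwise choose $1\ne g\in E$ and consider the exact sequence
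$$
0\to J\to\Delta_{G_0/\langle g\rangle}\to\Delta_{G_0/R_0}\to0,\qquad
J=\CC G_0\otimes_{\CC R_0}\Delta_{R_0/\langle g\rangle}.
$$
The set $G_0/R_0$ embeds in the set $Z$ from the proof of Theorem~\ref{thNull}.
By Theorem~\ref{thT} with $L=1$, the module $\Delta_{G_0/R_0}$ embeds in $V$.
The functor $\mathrm{Tor}_1^{\CC F}(\D(F),-)$ vanishes on submodules of $\D(F)$-vector spaces (properties (P2) and (P3) in~\cite{J24}).
Hence $\D(F)\otimes_{\CC F}J$ embeds in $M=\D(F)\otimes_{\CC F}\Delta_{G_0/\langle g\rangle}$.

The module $M$ is finitely generated over the skew Laurent polynomial ring $\D(F)G_0$.
Its localization is $H_1(G_0;\D(G_0))=V$.
Since $R$ is null, $\D(F)\otimes_{\CC F}J$ lies in the torsion submodule of $M$, which has finite dimension over $\D(F)$.
By Mackey's formula and (S4), $\D(F)\otimes_{\CC F}J$ has dimension $[G_0:FR_0]\cdot b(E)$, and $b(E)\ge1$.
So $E$ has finite rank and $R_0\not\le F$.
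Thus $R_0=E\rtimes\ZZ$.
\end{proof}

\section{Example: subgroups periodic under endomorphisms}
\label{sec5}
Scott's conjecture bounds the rank of the fixed subgroup of an automorphism of $F_n$ by $n$.
Its analogue in our setting, together with inertia, is the following theorem.

\begin{theorem}
Let $\Phi$ be a set of injective endomorphisms of a locally indicable group $G$, and let $W=\Per(\Phi)$.
Then for every virtually tame $U\le G$,
$$
\sum_{UgW}\beta(U\cap gWg^{-1})\le\beta(U).
$$
In particular, if $G$ is virtually tame then $\beta(W)\le b(G)$.
\label{thPer}
\end{theorem}
\begin{proof}
By Theorem~\ref{thHN} it suffices to show that $A_W$ is independent.
If it is not, choose $\D(W)$-independent vectors $v_1,\dots,v_n\in A_W$ with a shortest dependence $\sum d_kv_k=0$ over $\D(G)$, where $d_1=1$.
By (D1), the $v_k$ lie in $A_P$ for some finitely generated $P\le W$.

Each $\varphi\in\Phi$ has a positive power $\theta$ that fixes $P$ pointwise.
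It induces an additive map on $V$ that satisfies $\theta(dv)=\theta(d)\theta(v)$ and fixes the $v_k$.
So $\sum(\theta(d_k)-d_k)v_k=0$, and minimality gives $\theta(d_k)=d_k$ for all $k$.
Since $\Per(\theta)=\Per(\varphi)$, Lemma~\ref{lemFix} shows that $d_k\in\D(W)$.
This is a contradiction.
\end{proof}

For $G=F_n$ the theorem says that $\Per(\varphi)$ is inert, and so has rank at most $n$.
The restriction of $\varphi$ to it then has finite order.
By Dyer and Scott~\cite{DS75}, the fixed subgroup of $\varphi$ is a free factor of $\Per(\varphi)$.
So the bound of~\cite{BH92} and the inertia of the fixed subgroup~\cite{DV96} follow.
For fixed subgroups in surface groups see~\cite{WZ14,AJ22}.
In the following groups the theorem also holds with ordinary $L^2$-Betti numbers.

\begin{corollary}
Let $G$ be a limit group, a torsion-free one-relator group with negative immersions, or a torsion-free cubulated locally quasiconvex hyperbolic group.
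Let $W$ be the periodic subgroup of a set of injective endomorphisms of $G$.
Then $\sum_{UgW}b(U\cap gWg^{-1})\le b(U)$ for every $U\le G$.
\label{corPer}
\end{corollary}
\begin{proof}
By Corollary~\ref{corAbs} and Theorem~\ref{thPer}, we need only show that $G$ is tame and has no null subgroup isomorphic to $F_2$.

Limit groups are tame by Lemma~\ref{lemTame}(i).
They have the $L^2$-Hall property~\cite{BK23,FM23}: for every finitely generated $H\le G$, the space $H_1(H;\D(G))$ embeds in $H_1(G_1;\D(G))$ for some finite-index subgroup $G_1\ge H$.
Since $H_1(G_1;\D(G_1))=V$, no subgroup $F_2$ is null.

The other groups are virtually free-by-cyclic, by~\cite{KL24} and the appendix of~\cite{FLS26}.
So they have cohomological dimension at most $2$ and vanishing second $L^2$-Betti number~\cite{KL24}.
Their non-trivial finitely generated subgroups are finitely presented~\cite{FH99} and have $\chi\le0$, and hence map onto $\ZZ$.
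Thus Lemma~\ref{lemTame}(ii) applies.
These groups are locally quasiconvex and hyperbolic (see~\cite{Li25} for the one-relator case), so they contain no $F_n\rtimes\ZZ$ with $1\le n<\infty$.
By Proposition~\ref{prFbc} their null subgroups are cyclic.
\end{proof}

\begin{example}
Beyond free and surface groups, the periodic subgroup cannot in general be replaced by the fixed subgroup.
Take a compact orientable hyperbolic $3$-manifold with connected totally geodesic boundary of genus $h\ge3$.
Double it along the complement $\Sigma$ of a one-holed torus in its boundary.
The double is atoroidal and has a boundary of genus $2$.
By theorems of Thurston and Wise, its fundamental group $G$ is hyperbolic, locally quasiconvex and cubulated.
We have $b(G)=-\chi(G)=1$.
The involution exchanging the two halves has fixed subgroup $\pi_1\Sigma$, and $b(\pi_1\Sigma)=2h-3>1$.
\end{example}

\section{Open problems}
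\label{sec6}
The results leave the following questions.
\begin{itemize}
\item Is every locally indicable group tame?
If not, does Lemma~\ref{lemChain} still hold for all locally indicable groups?
Either would remove the hypothesis on $U$ from Theorems~\ref{thHN} and~\ref{thPer}.
\item Does every maximal null subgroup $R$ satisfy $b(R)=0$?
If so, a virtually tame group satisfies \eqref{eq1} exactly when all its subgroups containing $F_2$ have positive first $L^2$-Betti number.
\item Does Theorem~\ref{thT} have an analogue for torsion-free groups that satisfy the Atiyah conjecture but are not locally indicable?
\end{itemize}

\begin{thebibliography}{99}
\bibitem{AJ22} Y. Antol\'in and A. Jaikin-Zapirain, The Hanna Neumann conjecture for surface groups, Compos. Math. 158 (2022), 1850--1877.
\bibitem{AMS14} Y. Antol\'in, A. Martino and I. Schwabrow, Kurosh rank of intersections of subgroups of free products of right-orderable groups, Math. Res. Lett. 21 (2014), 649--661.
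\bibitem{BH92} M. Bestvina and M. Handel, Train tracks and automorphisms of free groups, Ann. of Math. 135 (1992), 1--51.
\bibitem{BK23} K. Brown and O. Kharlampovich, Quantifying separability in limit groups via representations, preprint, 2023.
\bibitem{DHS04} W. Dicks, D. Herbera and J. S\'anchez, On a theorem of Ian Hughes about division rings of fractions, Comm. Algebra 32 (2004), 1127--1149.
\bibitem{DL07} W. Dicks and P. A. Linnell, $L^2$-Betti numbers of one-relator groups, Math. Ann. 337 (2007), 855--874.
\bibitem{DV96} W. Dicks and E. Ventura, The group fixed by a family of injective endomorphisms of a free group, Contemp. Math. 195, Amer. Math. Soc., 1996.
\bibitem{DS75} J. L. Dyer and G. P. Scott, Periodic automorphisms of free groups, Comm. Algebra 3 (1975), 195--201.
\bibitem{FH99} M. Feighn and M. Handel, Mapping tori of free group automorphisms are coherent, Ann. of Math. 149 (1999), 1061--1077.
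\bibitem{FLS26} S. P. Fisher, M. Linton and P. S\'anchez-Peralta, Coherent RFRS groups, arXiv:2603.16763.
\bibitem{FM23} S. P. Fisher and I. Morales, The Hanna Neumann conjecture for graphs of free groups with cyclic edge groups, arXiv:2311.12910.
\bibitem{F15} J. Friedman, Sheaves on graphs, their homological invariants, and a proof of the Hanna Neumann conjecture, Mem. Amer. Math. Soc. 233 (2015).
\bibitem{Ho82} J. Howie, On locally indicable groups, Math. Z. 180 (1982), 445--461.
\bibitem{H54} A. G. Howson, On the intersection of finitely generated free groups, J. London Math. Soc. 29 (1954), 428--434.
\bibitem{J17} A. Jaikin-Zapirain, Approximation by subgroups of finite index and the Hanna Neumann conjecture, Duke Math. J. 166 (2017), 1955--1987.
\bibitem{J21} A. Jaikin-Zapirain, The universality of Hughes-free division rings, Selecta Math. 27 (2021).
\bibitem{J24} A. Jaikin-Zapirain, Free groups are $L^2$-subgroup rigid, arXiv:2403.09515.
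\bibitem{JL25} A. Jaikin-Zapirain and M. Linton, On the coherence of one-relator groups and their group algebras, Ann. of Math. 201 (2025); arXiv:2303.05976.
\bibitem{JL20} A. Jaikin-Zapirain and D. L\'opez-\'Alvarez, The strong Atiyah and L\"uck approximation conjectures for one-relator groups, Math. Ann. 376 (2020), 1741--1793.
\bibitem{KL24} D. Kielak and M. Linton, Virtually free-by-cyclic groups, Geom. Funct. Anal. 34 (2024); arXiv:2302.11500.
\bibitem{Li25} M. Linton, The geometry of subgroups of mapping tori of free groups, arXiv:2510.03145.
\bibitem{L02} W. L\"uck, $L^2$-invariants: theory and applications to geometry and $K$-theory, Springer, 2002.
\bibitem{M12} I. Mineyev, Submultiplicativity and the Hanna Neumann conjecture, Ann. of Math. 175 (2012), 393--414.
\bibitem{PT11} J. Peterson and A. Thom, Group cocycles and the ring of affiliated operators, Invent. Math. 185 (2011), 561--592.
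\bibitem{R13} A. Rosenmann, On the intersection of subgroups in free groups: echelon subgroups are inert, Groups Complex. Cryptol. 5 (2013); arXiv:1412.6908.
\bibitem{WZ14} J. Wu and Q. Zhang, The group fixed by a family of endomorphisms of a surface group, J. Algebra 417 (2014), 412--432.
\end{thebibliography}

\end{document}
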